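\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}

\title{Subexponential Bounds for Generalized Short Monochromatic Odd Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in any $k$-edge-coloring of $K_{r^k+1}$, some color class has a subgraph of diameter at most $r^{\sqrt{2k}+O(k^{1/4})}$ that is not $r$-colorable, improving the bound $O(k^{3/2}r^{k/2}\log r)$ of Luo and Xu. For $r=2$, which is a problem of Erd\H{o}s and Graham, we find a monochromatic odd cycle of length $O(k^2)$, improving the bound $O(k^{3/2}2^{k/2})$ of Janzer and Yip.
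\end{abstract}

\maketitle

\section{Introduction}

How large can a complete graph be if its edges are split among $k$ bipartite graphs? Recording the side of each vertex in each bipartition gives an injection into $\{0,1\}^k$, so there are at most $2^k$ vertices, and the $k$ coordinate cuts of $\{0,1\}^k$ show that this number is attained. One more vertex therefore forces a monochromatic odd cycle. The injection does not tell us how long that cycle is, which leads to the following question.

\begin{problem}[Erd\H{o}s--Graham~\cite{EG}]\label{prob:odd}
Estimate the least $L(k)$ for which a monochromatic odd cycle of length at most $L(k)$ appears in every $k$-edge-coloring of $K_{2^k+1}$.
\end{problem}

Day and Johnson~\cite{DJ} proved that $L(k)\ge 2^{\Omega(\sqrt{\log k})}$. In the other direction, Gir\~ao and Hunter~\cite{GH} saved a factor of $k^{1-o(1)}$ over the trivial bound $2^k+1$. Janzer and Yip~\cite{JY} then used the Lov\'asz theta function to obtain $L(k)=O(k^{3/2}2^{k/2})$, which to our knowledge is the best previous bound.

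The same injection, now into $[r]^k$, shows that a $k$-edge-coloring of $K_{r^k+1}$ always has a color class that is not $r$-colorable. Following a question of Alon, Luo and Xu~\cite{LX} asked how local a witness to this fact can be.

\begin{problem}[Luo--Xu~\cite{LX}]
Estimate the least $L_r(k)$ for which every $k$-edge-coloring of $K_{r^k+1}$ has a color class containing a subgraph that is not $r$-colorable and has diameter at most $L_r(k)$.
\end{problem}

For $r=2$ this is Problem~\ref{prob:odd}, as $L(k)=2L_2(k)+1$. Luo and Xu extended the arguments of \cite{DJ} and \cite{JY} to all $r$, proving that
\[2^{\Omega(\sqrt{\log k})}\le L_r(k)=O\bigl(k^{3/2}r^{k/2}\log r\bigr).\]
We show that $L_r(k)$ is subexponential in $k$. All implied constants in this paper are absolute.

\begin{theorem}\label{thm:main}
If $r\ge 2$ and $k\ge 1$ are integers, then
\[L_r(k)\le r^{\sqrt{2k}+O(k^{1/4})}.\]
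\end{theorem}

This improves the bound of Luo and Xu for all $r$ once $k$ exceeds an absolute constant. Like the upper bounds in \cite{JY,LX}, it is a special case of a statement that allows extra vertices.

\begin{theorem}\label{thm:gen}
Let $r\ge2$, $k\ge1$ and $n=(1+\delta)r^k$ be integers, where $0<\delta\le1$, and put $m=\log_r(1/\delta)$. In any $k$-edge-coloring of $K_n$, some color class has a subgraph that is not $r$-colorable and has diameter at most
\[k^2\,r^{\sqrt{2m}+O(m^{1/4}+1)}.\]
\end{theorem}

In this notation the corresponding bound in \cite{LX} is $O(k^{3/2}r^{m/2}\log r)$. Theorem~\ref{thm:main} is the case $m=k$, since $k^2\le r^{O(k^{1/4})}$.

For the original problem of Erd\H{o}s and Graham, a different argument gives a polynomial bound.

\begin{theorem}\label{thm:odd}
For every $k\ge1$ we have $L(k)\le 700k^2+1$. Equivalently, $L_2(k)\le 350k^2$.
\end{theorem}

Janzer and Yip~\cite[Section~3]{JY} observed that their method cannot go much below $2^{k/2}$, even if the theta function is replaced by another submultiplicative graph parameter. Such a parameter exceeds $2$ by $\Omega(g^{-2})$ on an odd cycle of length $g$, while the method can only afford an excess of about $2^{-k}$. We avoid this obstacle by constructing objects that tolerate much larger errors: an injection into $[r]^k$ for Theorem~\ref{thm:main}, and an invertible matrix for Theorem~\ref{thm:odd}.

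Both proofs borrow from earlier work. Cutting the color classes into balls was used for Problem~\ref{prob:odd} and its variants in \cite{GH,ACJMR}, and the randomized version we need goes back to Linial and Saks~\cite{LS} and Bartal~\cite{Bartal}. The proof of Theorem~\ref{thm:gen} makes random choices and then repairs the leftover components separately, in the spirit of Beck's approach to the local lemma~\cite{Beck}. The proof of Theorem~\ref{thm:odd} is an approximate form of the rank bound of Haemers~\cite{Haemers}, in the block version behind the projective rank~\cite{MR} and the fractional Haemers bound~\cite{BC}. It combines colors by tensor products, as in \cite{Lovasz,JY}, and turns unit vectors into anticommuting matrices, as in Tsirelson's construction~\cite{Tsirelson}.

Section~\ref{sec:prelims} collects the facts we need about random balls and block matrices. Theorem~\ref{thm:gen} is proved in Section~\ref{sec:gen} and Theorem~\ref{thm:odd} in Section~\ref{sec:odd}; these two sections are independent of each other. Section~\ref{sec:conclusion} discusses what remains open.

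\section{Preliminaries}\label{sec:prelims}

All graphs are finite, and $\log$ is the natural logarithm. We write $\dist(u,v)$ for graph distance, which is infinite between different components. The ball $B_G(v,\rho)$ is the subgraph of $G$ induced by the vertices within distance $\rho$ of $v$; its diameter is at most $2\rho$. A family of graphs \emph{covers} a vertex set $U$ if any two distinct vertices of $U$ are adjacent in at least one of the graphs.

\subsection{Random balls}

Let $G$ be a graph whose vertices are linearly ordered, and let $w\ge1$ be an integer. Suppose each vertex $z$ is given an integer radius $R_z\ge w$. We say that $z$ \emph{reaches} $v$ if $\dist(z,v)\le R_z+w$, and that $z$ \emph{captures} $v$ if $\dist(z,v)\le R_z-w$. Every vertex captures itself. Let $Z(v)$ be the set of vertices that reach $v$ and come strictly before the first vertex that captures $v$.

The next lemma is a form of the standard decomposition in \cite{LS,Bartal}. We include the short proof.

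\begin{lemma}\label{lem:radii}
Suppose $G$ has at most $N$ vertices, and let $0<\eps\le1$. The radii can be chosen at random so that $w\le R_z\le 4w\eps^{-1}\log(2N)$ always holds, and
\[\Pr\bigl[|Z(v)|\ge s\bigr]\le 2\eps^s\]
for every vertex $v$ and every integer $s\ge1$.
\end{lemma}

\begin{proof}
Put $p=\eps/(2w)$ and $R_z=w+T_z$, where the $T_z$ are independent and $\Pr[T_z\ge t]=(1-p)^t$ for all integers $t\ge0$. Reveal the radii in order. Given that $z$ reaches $v$, it captures $v$ with probability at least $(1-p)^{2w}\ge1-\eps$. If $|Z(v)|\ge s$, then the first $s$ vertices that reach $v$ all fail to capture it, and this has probability at most $\eps^s$.

Each $T_z$ exceeds $\log(2N)/p$ with probability at most $1/(2N)$. Condition on the event that none of them does. This event has probability at least $1/2$, so the conditioning at most doubles every probability. It also ensures that $R_z\le w+2w\eps^{-1}\log(2N)\le4w\eps^{-1}\log(2N)$.
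\end{proof}

\subsection{Block matrices}

A \emph{kernel} on $V$ of \emph{block size} $d$ is a real symmetric matrix $A$ with rows and columns indexed by $V\times[d]$. We view it as an array of $d\times d$ blocks $A(u,v)$ with $u,v\in V$. It \emph{vanishes on} a graph $G$ if $A(u,v)=0$ for every edge $uv$ of $G$. We write $A\preceq M$ when $M-A$ is positive semidefinite. For two kernels on $V$, define a third by
\[(A\odot A')(u,v)=A(u,v)\otimes A'(u,v).\]

\begin{lemma}\label{lem:product}
Let $A_i,M_i$ be kernels on $V$ with $0\preceq A_i\preceq M_i$ for $i\in[k]$. Then
\[0\preceq A_1\odot\dots\odot A_k\preceq M_1\odot\dots\odot M_k
\qquad\text{and}\qquad
\rank(A_1\odot\dots\odot A_k)\le\prod_{i=1}^k\rank A_i.\]
\end{lemma}

\begin{proof}
The kernel $A_1\odot\dots\odot A_k$ is a principal submatrix of $A_1\otimes\dots\otimes A_k$. This gives both its positive semidefiniteness and the rank bound. The remaining inequality follows from the identity
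\begin{equation}\label{eq:telescope}
M_1\odot\dots\odot M_k-A_1\odot\dots\odot A_k=\sum_{i=1}^k A_1\odot\dots\odot A_{i-1}\odot(M_i-A_i)\odot M_{i+1}\odot\dots\odot M_k,
\end{equation}
in which every summand is positive semidefinite.
\end{proof}

We also need the usual real Clifford matrices. For $1\le z\le q$, let
\[\gamma_z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(z-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(q-z)}.\]
These matrices are symmetric, square to the identity, and pairwise anticommute. Hence for $y\in\mathbb R^q$, the symmetric matrix $\gamma(y)=\sum_z y_z\gamma_z$ satisfies $\gamma(y)^2=\|y\|^2I$. In particular it has operator norm $\|y\|$, and it is orthogonal when $y$ is a unit vector.

\section{Proof of Theorem~\ref{thm:gen}}\label{sec:gen}

Fix $r\ge2$. Assuming that all large monochromatic balls are $r$-colorable, we try to inject the vertex set into $[r]^k$. A random decomposition of each color class determines most coordinates of most vertices. The undetermined coordinates fall into independent subproblems, and each of these is likely to involve only a few colors. We solve the subproblems by induction, which requires a version of the problem in which some coordinates are prescribed.

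\begin{definition}
Let $G$ be a graph on $V$, and let $w\ge1$ be an integer. A pair $(c,F)$, with $c\colon V\to[r]$ and $F\subseteq V$, is \emph{$w$-stable} for $G$ if every ball of radius $w$ in $G$ is $r$-colorable, and $c$ is a proper coloring of $B_G(v,w)$ for every $v\in F$.

A \emph{$w$-system} with $k$ colors on $V$ is a family $(G_i,c_i,F_i)_{i\in[k]}$ such that the graphs $G_i$ on $V$ cover $V$, and each $(c_i,F_i)$ is $w$-stable for $G_i$. An \emph{embedding} of a set $U\subseteq V$ is an injection $\phi\colon U\to[r]^k$ such that $\phi(v)_i=c_i(v)$ whenever $v\in U\cap F_i$.

Let $W(k)$ be the least $w$ such that every $w$-system with $k$ colors has an embedding of its whole vertex set, with $W(k)=\infty$ if there is no such $w$.
\end{definition}

Stability is preserved when we decrease $w$ or pass to an induced subgraph. We have $W(1)=1$: with one color, $G_1$ is complete, so we can take $\phi=c_1$ if $F_1\ne\emptyset$, and any proper $r$-coloring otherwise.

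Our first lemma trades a smaller stability radius for a larger set of prescribed vertices.

\begin{lemma}\label{lem:refine}
Let $G$ be a graph with at most $N$ vertices, let $w'\ge1$ be an integer, and let $0<\eps\le1$. Suppose $(c,F)$ is $w$-stable for $G$, where $w\ge18w'\eps^{-1}\log(2N)$. Then there is a random $w'$-stable pair $(c',F')$ such that $F\subseteq F'$, the maps $c'$ and $c$ agree on $F$, and $\Pr[v\notin F']\le\eps$ for every vertex $v$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:radii} with $w'$ and $\eps/2$ in place of $w$ and $\eps$. All radii are at most $\Lambda=8w'\eps^{-1}\log(2N)$, and $w'+2\Lambda\le w$. Let $P_z$ be the set of vertices $v$ for which $z$ is the first vertex with $\dist(z,v)\le R_z$. The sets $P_z$ partition the vertex set, and each of them induces an $r$-colorable graph because it lies in $B_G(z,w)$.

If some vertex of $P_z$ is within distance $w'$ of a vertex $v\in F$, then $P_z$ lies in $B_G(v,w)$, so $c$ is proper on $P_z$. In this case set $c'=c$ on $P_z$. On every other part, let $c'$ be any proper $r$-coloring. Put $F'=F\cup\{v:Z(v)=\emptyset\}$, so that $\Pr[v\notin F']\le\eps$.

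It remains to check that $c'$ is proper on $B_G(v,w')$ for $v\in F'$. If $v\in F$, then $c'=c$ on this ball. If $Z(v)=\emptyset$, let $z$ be the first vertex that captures $v$. No earlier vertex reaches $v$, so the ball is contained in $P_z$, where $c'$ is proper.
\end{proof}

For the next two lemmas, fix a $w$-system with $k$ colors on $V$, together with parameters $N,w',\eps$ that satisfy the hypotheses of Lemma~\ref{lem:refine} and $8kr\eps\le1$. Apply that lemma independently in each color to obtain pairs $(c_i',F_i')$. By stability,
\begin{equation}\label{eq:nonedge}
\text{if $u,v\in F_i'$ and $c_i'(u)=c_i'(v)$, then $uv$ is not an edge of $G_i$.}
\end{equation}
The existence of these random pairs already gives a crude bound on the size of a set covered by few colors.

\begin{lemma}\label{lem:crude}
If $I\subseteq[k]$ and the graphs $G_i$ with $i\in I$ cover $U\subseteq V$, then $|U|\le2r^{|I|}$.
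\end{lemma}

\begin{proof}
By \eqref{eq:nonedge}, the map $u\mapsto(c_i'(u))_{i\in I}$ is injective on $U\cap\bigcap_{i\in I}F_i'$. The expected size of this set is at least $(1-k\eps)|U|\ge|U|/2$.
\end{proof}

For $v\in V$, define its set of \emph{free colors} and its \emph{box} by
\[J(v)=\{i\in[k]:v\notin F_i'\},\qquad Q(v)=\{x\in[r]^k: x_i=c_i'(v)\text{ for all }i\notin J(v)\}.\]
Join two vertices when their boxes intersect, and call the components of the resulting graph \emph{clusters}. For a cluster $C$, put $J(C)=\bigcup_{v\in C}J(v)$. A cluster may have many vertices, but we now show that it is unlikely to have many free colors.

\begin{lemma}\label{lem:cluster}
Let $v\in V$, let $C$ be the cluster containing $v$, and let $j\ge1$ be an integer. Then
\[\Pr\bigl[|J(C)|\ge j\bigr]\le r^{\binom j2}(4kr\eps)^j.\]
\end{lemma}

\begin{proof}
For $I\subseteq[k]$, let
\[U(I)=\{u\in V: u\in F_i'\text{ and }c_i'(u)=c_i'(v)\text{ for all }i\notin I\}.\]
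This set depends only on the random choices in the colors outside $I$. By \eqref{eq:nonedge} it is covered by the graphs $G_i$ with $i\in I$, so Lemma~\ref{lem:crude} shows that $|U(I)|\le2r^{|I|}$ in every outcome.

Suppose that $|J(C)|\ge j$. List the vertices of $C$, starting from $v$, so that the box of each later vertex meets the box of an earlier one. Let $u_1,u_2,\dots$ be, in order, the vertices in the list having a free color that is not free at any earlier vertex. Put $I_b=J(u_1)\cup\dots\cup J(u_b)$, and let $a$ be the least index with $|I_a|\ge j$. Then
\begin{equation}\label{eq:chain}
\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_a\subseteq[k],\qquad |I_{a-1}|<j\le|I_a|.
\end{equation}
Every vertex listed up to and including $u_b$ has all its free colors in $I_b$. These vertices are connected through intersecting boxes, so $c_i'$ is constant on them for each $i\notin I_b$. Thus $u_b\in U(I_b)$, and for each $b\in[a]$ the following event occurs:
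\[\mathcal E_b:\quad\text{some $u\in U(I_b)$ satisfies $I_b\setminus I_{b-1}\subseteq J(u)$.}\]

Now fix a chain as in \eqref{eq:chain}, and write $s=|I_a|$. The event $\mathcal E_b$ depends only on the colors outside $I_{b-1}$. Hence revealing the colors outside $I_b$ determines $\mathcal E_{b+1},\dots,\mathcal E_a$ as well as $U(I_b)$. Given this information, independence of the colors and a union bound over $U(I_b)$ show that $\mathcal E_b$ has probability at most $2r^{|I_b|}\eps^{|I_b\setminus I_{b-1}|}$. Multiplying these bounds for $b=a,a-1,\dots,1$ gives
\[\Pr[\mathcal E_1\cap\dots\cap\mathcal E_a]\le2^a\,r^{|I_1|+\dots+|I_a|}\,\eps^s\le r^{\binom j2}(2r\eps)^s.\]
Here we used that $a\le s$, and that $|I_1|,\dots,|I_{a-1}|$ are distinct positive integers less than $j$.

A chain with $|I_a|=s$ is specified by listing the elements of $I_a$ and splitting the list into intervals, so there are at most $k^s2^{s-1}$ such chains. Since $4kr\eps\le1/2$, we conclude that
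\[\Pr\bigl[|J(C)|\ge j\bigr]\le\frac12\,r^{\binom j2}\sum_{s\ge j}(4kr\eps)^s\le r^{\binom j2}(4kr\eps)^j.\qedhere\]
\end{proof}

Embedding the clusters one at a time reduces the number of colors from $k$ to $j-1$.

\begin{lemma}\label{lem:reduce}
Let $2\le j\le k+1$ and $0<\eta\le1$. Suppose that $|V|\le2r^k$ and
\begin{equation}\label{eq:w}
w\ge432k^2(\log r)\,\eta^{-1/j}\,r^{(j+1)/2}\,W(j-1).
\end{equation}
Then every $w$-system with $k$ colors on $V$ has an embedding of a set $V'$ with $|V\setminus V'|\le\eta|V|/4$.
\end{lemma}

\begin{proof}
Take
\[N=2r^k,\qquad w'=W(j-1),\qquad\eps=\frac{\eta^{1/j}}{8k\,r^{(j+1)/2}}.\]
Then $8kr\eps\le1$. Since $\log(2N)\le3k\log r$, the bound \eqref{eq:w} gives $w\ge18w'\eps^{-1}\log(2N)$, so the construction above applies. By Lemma~\ref{lem:cluster}, each vertex lies in a cluster with at least $j$ free colors with probability at most $2^{-j}\eta\le\eta/4$. Fix an outcome with at most $\eta|V|/4$ such vertices, and let $V'$ be the union of the remaining clusters.

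Let $C\subseteq V'$ be a cluster, and choose $I\subseteq[k]$ with $J(C)\subseteq I$ and $|I|=j-1$. For $i\notin I$, we have $C\subseteq F_i'$ and $c_i'$ is constant on $C$, so $C$ spans no edge of $G_i$ by \eqref{eq:nonedge}. Therefore $(G_i[C],c_i'|_C,F_i'\cap C)_{i\in I}$ is a $w'$-system with $j-1$ colors on $C$. By the choice of $w'$, it has an embedding $C\to[r]^I$. Appending the coordinates $c_i'(v)$ for $i\notin I$ gives an injection $C\to[r]^k$ that sends each $v$ into $Q(v)$.

Vertices in different clusters have disjoint boxes, so these maps combine into an injection $\phi\colon V'\to[r]^k$. If $v\in V'\cap F_i$, then $v\in F_i'$, and hence $\phi(v)_i=c_i'(v)=c_i(v)$. Thus $\phi$ is an embedding for the original system.
\end{proof}

Iterating this reduction bounds $W(k)$. We make no attempt to optimize the constant, as it only affects the lower-order term in Theorem~\ref{thm:gen}.

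\begin{lemma}\label{lem:W}
For every $k\ge1$ we have $W(k)\le r^{70\sqrt k}$.
\end{lemma}

\begin{proof}
We use induction on $k$, starting from $W(1)=1$. For $k\ge2$, let $j=\lceil\sqrt{2k}\rceil$. Then $1\le j-1\le2k/3$, so $W(j-1)$ is finite. Take $\eta=r^{-k}$, and let $w$ be the least integer satisfying \eqref{eq:w}.

Consider a $w$-system with $k$ colors on $V$. If $|V|\le2r^k$, then the embedding from Lemma~\ref{lem:reduce} misses at most $1/2$ of a vertex, so it is an embedding of $V$. The case $|V|>2r^k$ cannot occur, because restricting the system to $2r^k$ vertices would give an injection of them into $[r]^k$. Hence $W(k)\le w$.

We have $k/j+(j+1)/2\le\sqrt{2k}+1$ and $\log r\le r$, so
\[W(k)\le512k^2\,r^{\sqrt{2k}+2}\,W(j-1)\le r^{\sqrt{2k}+2\log_2k+11}\,W(j-1)\le r^{12\sqrt k}\,W(j-1).\]
The claim follows since $12+70\sqrt{2/3}<70$.
\end{proof}

One more application of Lemma~\ref{lem:reduce} completes the argument.

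\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Since $\delta r^k$ is a positive integer, we have $0\le m\le k$. Let $j=\max\{2,\lceil\sqrt{2m}\rceil\}$, so that $2\le j\le k+1$ and $\sqrt{2m}\le j\le\sqrt{2m}+2$. Take $\eta=\delta=r^{-m}$, and let $w$ be the least integer satisfying \eqref{eq:w}. We have $m/j+(j+1)/2\le\sqrt{2m}+3/2$, and Lemma~\ref{lem:W} gives $W(j-1)\le r^{O(m^{1/4}+1)}$. Therefore
\[2w\le k^2\,r^{\sqrt{2m}+O(m^{1/4}+1)}.\]

Let $G_1,\dots,G_k$ be the color classes, and suppose that every ball of radius $w$ in every $G_i$ is $r$-colorable. Then $(G_i,c_i,\emptyset)_{i\in[k]}$ is a $w$-system for any choice of the maps $c_i$. As $n\le2r^k$, Lemma~\ref{lem:reduce} injects at least
\[n-\frac{\delta n}4\ge(1+\delta)r^k-\frac{\delta r^k}2>r^k\]
vertices into $[r]^k$, which is impossible. So some monochromatic ball of radius $w$ is not $r$-colorable, and its diameter is at most $2w$.
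\end{proof}

\section{A polynomial bound for odd cycles}\label{sec:odd}

Suppose that for each color we could find a kernel with identity diagonal blocks that vanishes on the color class and has rank at most twice its block size. The $\odot$-product of these kernels would be an identity matrix, and comparing its size with its rank would give $n\le2^k$. We will show that it is enough for the kernels to vanish approximately, with errors of order $1/k$, provided that the errors are measured as follows.

\begin{definition}
Let $G$ be a graph on $V$, and let $\beta\colon V\to[0,\infty)$. A \emph{representation of $G$ with error $\beta$} is a positive semidefinite kernel $A$ on $V$, of some block size $d$, with the following properties.
\begin{enumerate}
\item[(i)] We have $\rank A\le2d$, and $A(v,v)=I$ for all $v\in V$.
\item[(ii)] There are kernels $\Delta$ and $D$ with $-D\preceq\Delta\preceq D$ such that $A-\Delta$ and $D$ both vanish on $G$, and such that $\Delta(v,v)=0$ and $D(v,v)\preceq\beta(v)I$ for all $v\in V$.
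\end{enumerate}
\end{definition}

The requirement that $D$ vanish on $G$ is what prevents the errors from accumulating over the exponentially many pairs of vertices.

\begin{lemma}\label{lem:rank}
Let $G_1,\dots,G_k$ be graphs on $V$ that cover $V$, and suppose each $G_i$ has a representation with error $\beta_i$. If $\sum_{i=1}^k\beta_i(v)<1/2$ for every $v\in V$, then $|V|\le2^k$.
\end{lemma}

\begin{proof}
Let $A_i,\Delta_i,D_i$ be the kernels for $G_i$, and let $d_i$ be their block size. Put $M_i=A_i-\Delta_i+D_i$. Then $M_i$ vanishes on $G_i$, and
\[0\preceq A_i\preceq M_i,\qquad 0\preceq M_i-A_i\preceq2D_i,\qquad M_i(v,v)=I+D_i(v,v)\succeq I.\]
Applying Lemma~\ref{lem:product} to each summand in \eqref{eq:telescope}, we get $A_1\odot\dots\odot A_k\succeq M$, where
\[M=M_1\odot\dots\odot M_k-\sum_{i=1}^kM_1\odot\dots\odot M_{i-1}\odot(2D_i)\odot M_{i+1}\odot\dots\odot M_k.\]

Any two distinct vertices $u,v$ are adjacent in some $G_\ell$. In each product above, the $\ell$th factor is $M_\ell$ or $2D_\ell$, and both of these vanish on $G_\ell$. Hence $M(u,v)=0$, so $M$ is block diagonal. Since $D_i(v,v)\preceq\beta_i(v)I\preceq\beta_i(v)M_i(v,v)$, its diagonal blocks satisfy
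\[M(v,v)\succeq\Bigl(1-2\sum_{i=1}^k\beta_i(v)\Bigr)\,M_1(v,v)\otimes\dots\otimes M_k(v,v).\]
The right-hand side is positive definite. Thus $M$ is positive definite, and so is $A_1\odot\dots\odot A_k$. By the rank bound in Lemma~\ref{lem:product},
\[|V|\,d_1\cdots d_k=\rank(A_1\odot\dots\odot A_k)\le2^kd_1\cdots d_k.\qedhere\]
\end{proof}

Next we build a representation with small error for a graph with no short odd cycles. Around each vertex $z$, the parity of the distance to $z$ is a proper $2$-coloring of a large ball. We pass gradually from one such coloring to the next, obtaining unit vectors that are almost antipodal along every edge.

\begin{lemma}\label{lem:rep}
Let $G$ be a graph on $[n]$, let $w\ge1$ and $R_1,\dots,R_n\ge w$ be integers, and define $Z(v)$ as in Section~\ref{sec:prelims}. Suppose $G$ has no odd cycle of length at most $2(\max_zR_z+w)+1$. Then $G$ has a representation with error
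\[\beta(v)=\frac{\pi}{2w}\,|Z(v)|.\]
\end{lemma}

\begin{proof}
Write $\lambda=\pi/(2w)$. An edge between two vertices at the same distance $t$ from $z$ yields a closed walk of length $2t+1$. Hence
\begin{equation}\label{eq:sphere}
\text{for $t\le R_z+w$, the vertices at distance exactly $t$ from $z$ form an independent set.}
\end{equation}

\emph{The kernel.} For $z\in[n]$ and an integer $t\ge0$, define
\[\theta_z(t)=\begin{cases}\pi/2&\text{if }t\le R_z,\\ \lambda(R_z+w-t)&\text{if }R_z\le t\le R_z+w,\\0&\text{if }t\ge R_z+w,\end{cases}
\qquad\sigma_z(t)=(-1)^t\sin\theta_z(t),\qquad\kappa_z(t)=\cos\theta_z(t).\]
Also set $\sigma_z(\infty)=0$ and $\kappa_z(\infty)=1$. Let $e_1,\dots,e_{n+1}$ be the standard basis of $\mathbb R^{n+1}$. For each vertex $v$, put $y_{n+1}(v)=e_{n+1}$, and for $z=n,\dots,1$ define
\[y_z(v)=\sigma_z(\dist(z,v))\,e_z+\kappa_z(\dist(z,v))\,y_{z+1}(v).\]
By downward induction, $y_z(v)$ is a unit vector in the span of $e_z,\dots,e_{n+1}$. So $U_v=\gamma(y_1(v))$ is a symmetric orthogonal matrix of order $d=2^{n+1}$. Define
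\[A(u,v)=\tfrac12(I+U_uU_v)=\tfrac12U_u(U_u+U_v).\]
Then $A(v,v)=I$. Moreover $A=\frac12H^TH$, where $H$ is the $2d\times nd$ matrix whose $v$th block column consists of $I$ above $U_v$. Thus $A$ is positive semidefinite and satisfies (i).

\emph{The value on an edge.} For vertices $z,u$ and a distance $t'$, write $t=\dist(z,u)$ and set
\[h_z(u,t')=\bigl(\sigma_z(t)+\sigma_z(t')\bigr)e_z+\bigl(\kappa_z(t)-\kappa_z(t')\bigr)y_{z+1}(u).\]
When $|t-t'|=1$, the signs $(-1)^t$ and $(-1)^{t'}$ are opposite. As $e_z$ and $y_{z+1}(u)$ are orthonormal, in this case
\begin{equation}\label{eq:h}
\|h_z(u,t')\|^2=\bigl(\sin\theta_z(t)-\sin\theta_z(t')\bigr)^2+\bigl(\cos\theta_z(t)-\cos\theta_z(t')\bigr)^2\le\bigl(\theta_z(t)-\theta_z(t')\bigr)^2\le\lambda^2.
\end{equation}

Now let $uv$ be an edge. With $t'=\dist(z,v)$, the recursion gives
\[y_z(u)+y_z(v)=h_z(u,t')+\kappa_z(t')\bigl(y_{z+1}(u)+y_{z+1}(v)\bigr).\]
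Put $p_z(v)=\prod_{z'<z}\kappa_{z'}(\dist(z',v))\in[0,1]$. We have $p_{n+1}(v)=0$ because $\kappa_v(0)=0$, so iterating yields
\begin{equation}\label{eq:sum}
y_1(u)+y_1(v)=\sum_{z=1}^np_z(v)\,h_z(u,\dist(z,v)).
\end{equation}

Suppose the $z$th term of \eqref{eq:sum} is nonzero, and let $t=\dist(z,u)$ and $t'=\dist(z,v)$. If $t=t'$, then $t>R_z+w$ by \eqref{eq:sphere}, and the term vanishes. So $|t-t'|=1$. By \eqref{eq:h} we have $\theta_z(t)\ne\theta_z(t')$, which forces $t,t'\in[R_z,R_z+w]$. In particular, $z$ reaches both $u$ and $v$ and captures neither. If some $z'<z$ captured $u$ or $v$, then we would have $\dist(z',v)\le R_{z'}$ and hence $p_z(v)=0$. Therefore $z\in Z(u)\cap Z(v)$.

\emph{The error.} Let $\alpha=(z,t,t')$ range over the triples of integers with $z\in[n]$, $t,t'\in[R_z,R_z+w]$ and $|t-t'|=1$. Write
\[S_{z,t}=\{v:z\in Z(v)\text{ and }\dist(z,v)=t\}.\]
Define $d\times nd$ matrices $X_\alpha$ and $Y_\alpha$, each consisting of one $d\times d$ block per vertex, by
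\[X_\alpha(u)=\lambda^{-1/2}\,\gamma(h_z(u,t'))\,U_u\quad\text{for }u\in S_{z,t},\qquad
Y_\alpha(v)=\lambda^{1/2}\,p_z(v)\,I\quad\text{for }v\in S_{z,t'},\]
with all other blocks zero. By \eqref{eq:h}, every block has operator norm at most $\lambda^{1/2}$. Apply $\gamma$ to \eqref{eq:sum} and multiply on the left by $U_u/2$. In view of the description of the nonzero terms, we obtain
\[A(u,v)=\frac12\sum_\alpha X_\alpha(u)^TY_\alpha(v)\qquad\text{for every edge $uv$, in either order.}\]
Since $A(u,v)=A(v,u)^T$, the same identity holds with $X_\alpha$ and $Y_\alpha$ interchanged. Now set
\[\Delta=\frac14\sum_\alpha\bigl(X_\alpha^TY_\alpha+Y_\alpha^TX_\alpha\bigr),\qquad D=\frac14\sum_\alpha\bigl(X_\alpha^TX_\alpha+Y_\alpha^TY_\alpha\bigr).\]

We check (ii). We have just seen that $A-\Delta$ vanishes on $G$. The kernel $D$ vanishes on $G$ because each $S_{z,t}$ is independent by \eqref{eq:sphere}, and $\Delta(v,v)=0$ because $S_{z,t}$ and $S_{z,t'}$ are disjoint. Also
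\[D\pm\Delta=\frac14\sum_\alpha(X_\alpha\pm Y_\alpha)^T(X_\alpha\pm Y_\alpha)\succeq0.\]
Finally, for each vertex $v$, at most $2|Z(v)|$ of the blocks $X_\alpha(v)$ and at most $2|Z(v)|$ of the blocks $Y_\alpha(v)$ are nonzero. Hence $D(v,v)\preceq\lambda|Z(v)|\,I$.
\end{proof}

It remains to choose the radii so that the total error is small at every vertex.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $n=2^k+1$. Suppose that a $k$-edge-coloring of $K_n$, with color classes $G_1,\dots,G_k$, has no monochromatic odd cycle of length at most $700k^2+1$. Apply Lemma~\ref{lem:radii} independently to each $G_i$ with $N=2^{k+1}$, $w=10k$ and $\eps=1/4$, and denote the resulting sets by $Z_i(v)$. Every radius satisfies
\[R_z+w\le16w(k+2)\log2+w\le35wk=350k^2,\]
so Lemma~\ref{lem:rep} applies to each $G_i$ in every outcome.

For each color $i$ and vertex $v$,
\[\mathbb E\,2^{|Z_i(v)|}=1+\sum_{s\ge1}2^{s-1}\Pr\bigl[|Z_i(v)|\ge s\bigr]\le1+\sum_{s\ge1}2^{-s}=2.\]
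By independence and Markov's inequality, $\sum_i|Z_i(v)|\ge2k+2$ has probability at most $2^k/2^{2k+2}=2^{-k-2}$. Since $n\le2^{k+1}$, there is an outcome in which $\sum_i|Z_i(v)|\le2k+1\le3k$ for all $v$. In this outcome, the errors given by Lemma~\ref{lem:rep} satisfy
\[\sum_{i=1}^k\beta_i(v)\le\frac{\pi}{20k}\cdot3k<\frac12\]
at every vertex. Lemma~\ref{lem:rank} now gives $n\le2^k$, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Together with \cite{DJ}, Theorem~\ref{thm:odd} shows that $2^{\Omega(\sqrt{\log k})}\le L(k)\le O(k^2)$. We do not know whether $L(k)$ grows at least as fast as a power of $k$.

In the colorings of Day and Johnson, every color class has a homomorphism to a long odd cycle (see also \cite{Zhu}). For such colorings Lemma~\ref{lem:rank} gives a linear bound. Indeed, let $g\ge3$ be odd, and let $f$ be a homomorphism from $G$ to the cycle $C_g$ with vertices $0,\dots,g-1$ in order. Put
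\[A(u,v)=\cos\Bigl(\frac{\pi(g-1)}{2g}\bigl(f(u)-f(v)\bigr)\Bigr).\]
This kernel is positive semidefinite of rank at most $2$, and $|A(u,v)|=\sin(\pi/(2g))$ whenever $f(u)$ and $f(v)$ are adjacent. Let $\Delta$ agree with $A$ on these pairs and be zero elsewhere. Let $D(u,v)=\pi/g$ if $f(u)=f(v)$, and $D(u,v)=0$ otherwise. The kernels $D\pm\Delta$ are blowups of diagonally dominant matrices, so $A$ is a representation with error $\pi/g$. Consequently, if all $k$ color classes of $K_{2^k+1}$ have homomorphisms to $C_g$, then $g\le2\pi k$.

For fixed $r\ge3$ we have not obtained a polynomial bound, and it would be interesting to know whether one exists. The proof of Lemma~\ref{lem:rep} relies on local $2$-colorings being given by the parity of a distance, which has no analogue for $r\ge3$. In Section~\ref{sec:gen}, the exponent $\sqrt{2k}$ comes from balancing the union bound over all vertices against the factor $r^{\binom j2}$ in Lemma~\ref{lem:cluster}. Finally, our results are aimed at small $\delta$. When $\delta$ is relatively large, the bounds obtained from \cite{JY,LX,ACJMR} are stronger than Theorem~\ref{thm:gen}.

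\end{document}
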